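\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kb}{\overline{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
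\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cores}{cor}

\begin{document}
\title[Eisenstein classes and fundamental groups]{On the Eisenstein classes and the fundamental group of once-punctured elliptic curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elliptic curve over a $p$-adic field is not determined by its $p$-adic Tate module, even up to isogeny. We prove that it is determined up to isomorphism by its rational Tate module together with its Eisenstein classes. We deduce that the Grothendieck conjecture for once-punctured elliptic curves holds for the $\Q_p$-unipotent fundamental group, and already for its centre-by-metabelian quotient, whereas the metabelian quotient does not suffice. The results hold for every prime $p$, for every type of reduction, and over every discretely valued field of mixed characteristic $(0,p)$.
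\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\setcounter{section}{-1}

\section{Introduction}

\subsection{Introduction}

In his paper \cite{Mo1}, Mochizuki proved the anabelian conjecture of Grothendieck over sub-$p$-adic fields, that is, over subfields of finitely generated extensions of $\Q_p$. A hyperbolic curve over such a field $K$ is determined by the outer action of $G_K$ on the maximal pro-$p$ quotient $\Pi$ of its geometric fundamental group. The simplest hyperbolic curve of positive genus is an elliptic curve $E$ minus its origin. In this case the abelianization of $\Pi$ is the Tate module of $E$, and over a $p$-adic field this carries little information. For example, if $E$ has ordinary reduction and its Serre--Tate parameter $q$ has infinite order, then the uncountably many curves with parameters $q^s$, $s\in\Z_p^\times$, all have the same Tate module. The aim of the present paper is to find out how much of $\Pi$ is needed to recover $E$.

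This question has two standard forms. The first is the $m$-step solvable Grothendieck conjecture, which asks whether $\Pi$ may be replaced by its maximal solvable quotient of derived length $m\geq 2$. Nakamura \cite{Na1} obtained $m=2$ for the line minus four points over certain number fields, and Yamaguchi \cite{Ya} treated affine curves over finitely generated fields, for larger $m$, by reduction to finite fields. Over $p$-adic fields, the best published result known to us is Mochizuki's, which requires $m\geq5$ (\cite{Mo1} \S18). The second form asks whether $\Pi$ may be replaced by the Lie algebra of its $\Q_p$-unipotent completion. This is a $p$-adic counterpart of the Torelli theorems of Hain \cite{Ha} and Pulte \cite{Pu}. Mochizuki's proof passes to finite coverings of the curve, and these are not visible in the Lie algebra.

We answer both questions for once-punctured elliptic curves. Our main result, Theorem \ref{thm: torelli}, is a Torelli theorem for the Eisenstein classes, which are the specializations of the elliptic polylogarithm of Beilinson and Levin \cite{BL}. It states that an isomorphism of rational Tate modules which preserves these classes comes from an isomorphism of elliptic curves. We deduce in Theorem \ref{thm: GC} that the curve is determined by the centre-by-metabelian quotient of the Lie algebra. In particular, three solvable steps suffice.

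The base field may be any field of characteristic zero with a discrete valuation of residue characteristic $p$. There is no condition on the residue field. Even for the whole group $\Pi$, this goes beyond the generalized sub-$p$-adic fields treated in \cite{Mo2}.

Our proof has two main ingredients. The first is the relation between the fundamental group of a punctured elliptic curve and the division values of the theta function. It is due to Bloch, Tsunogai \cite{Ts} and Nakamura \cite{Na2}, and we include a proof of the version that we need. The second is the Manin--Mumford theorem, which we apply to $E_1\times E_2\times\Gm$. Bogomolov and Tschinkel \cite{BT} used this theorem on $E_1\times E_2$ in a similar way, to compare the values of functions at the torsion points of two elliptic curves.

In the appendix, we recall an observation of Chen and Deligne \cite{CD}, which shows that two solvable steps are not enough.

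\tableofcontents

\subsection{Overview}

We now describe the results more precisely. We fix a prime $p$. We call a field \emph{$p$-discrete} if it has characteristic zero and admits a discrete valuation whose residue field has characteristic $p$. This property passes to subfields and, by means of Gauss valuations, to finitely generated extensions. Hence every sub-$p$-adic field is $p$-discrete.

For an elliptic curve $E$ over $K$, we write $T$ for its $p$-adic Tate module and put $V=T\otimes\Q$. Objects attached to two curves $E_1$, $E_2$ carry the corresponding index.

In \S1, we use the theta function to define a distribution on $V\setminus\{0\}$, which we call the Eisenstein distribution. We then relate it to the Eisenstein classes
$$
\Eis^k(E)\in H^1(K,\Sym^kV(1)).
$$
In \S2, we prove that this distribution determines the curve. This gives the following.

\begin{theorem}[=Theorem \ref{thm: torelli}]
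Let $E_1$, $E_2$ be elliptic curves over a $p$-discrete field $K$. Let $\varphi\colon V_1\to V_2$ be a $G_K$-equivariant isomorphism, and let $c\in\Q_p^\times$. Suppose that
$$
(\Sym^k\varphi)(\Eis^k(E_1))=c\,\Eis^k(E_2)
$$
for all sufficiently large even $k$. Then $c=1$, and $\varphi$ is induced by a unique isomorphism $E_1\cong E_2$ over $K$.
\end{theorem}

The idea is that the vanishing of the moments of a Kummer class forces the class to become trivial over the $p$-power division field. It follows that certain ratios of theta values on $E_1$ and $E_2$ are roots of unity. This is an algebraic condition, to which the Manin--Mumford theorem applies.

In \S3, we turn to the fundamental group of $X=E\setminus\{0\}$. Let $\fp$ be the Lie algebra of the $\Q_p$-unipotent completion of $\Pi$. We denote its closed derived series by $\fp'=\fp^{(1)}$, $\fp''=\fp^{(2)}$, and so on.

\begin{theorem}[=Theorem \ref{thm: GC}]
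Let $K$ be a $p$-discrete field. Let $\fl$ stand for $\fp/[\fp,\fp'']$, for $\fp/\fp^{(m)}$ with $m\geq3$, or for $\fp$.
\begin{enumerate}
\item For every $G_K$-equivariant outer isomorphism $\fl_1\to\fl_2$, the induced map $V_1\to V_2$ comes from a unique isomorphism $X_1\cong X_2$ over $K$.
\item Suppose that $E_1(L)[p^\infty]$ is finite for every finite extension $L/K$, as is the case if $K$ is sub-$p$-adic. Then the $K$-isomorphisms $X_1\to X_2$ correspond bijectively to the $G_K$-equivariant outer isomorphisms $\fl_1\to\fl_2$.
\end{enumerate}
\end{theorem}

\section{The Eisenstein distribution and the Eisenstein classes}

In this section, $E$ is an elliptic curve over an arbitrary field $K$ of characteristic zero. We write elements of $T$ as $t=(t_n)$ with $t_n\in E[p^n]$.

\subsection{The theta function and its division values}

We begin by recalling the algebraic form of the theta function.

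\begin{proposition}[\cite{Ka} Proposition 1.3]\label{prop: kato}
Let $a>1$ be an integer prime to $6$. There is a unique function $\theta_a\in K(E)^\times$ with divisor $a^2[0]-E[a]$ which is equal to its norm under $[b]\colon E\to E$ for every integer $b$ prime to $a$. For two such integers $a$ and $b$, we have
\begin{equation}\label{eq: ab}
\theta_a^{b^2}/[b]^*\theta_a=\theta_b^{a^2}/[a]^*\theta_b .
\end{equation}
\end{proposition}

By uniqueness, $\theta_a$ is even. From now on, $a$ denotes an integer greater than $1$ and prime to $6p$. For a field $L$ we put $L^\times_\Q=L^\times\otimes\Q$, written multiplicatively. Thus $\Kb^\times_\Q$ is the quotient of $\Kb^\times$ by the roots of unity.

\begin{definition}
Let $P\in E[p^\infty]$ be non-zero. We define the \emph{Siegel value} at $P$ by
$$
g(P)=\theta_a(P)^{1/(a^2-1)}\in K(P)^\times_\Q,
$$
where $a$ is chosen so that $aP=P$. By \eqref{eq: ab}, this does not depend on $a$.
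\end{definition}

\begin{lemma}\label{lem: siegel}
The Siegel values have the following properties.
\begin{enumerate}
\item We have $g(-P)=g(P)$ and $g(\sigma P)=\sigma g(P)$ for $\sigma\in G_K$. For every $a$, we have $\theta_a(P)=g(P)^{a^2}/g(aP)$.
\item We have the distribution relations
$$
\prod_{pQ=P}g(Q)=g(P),\qquad \prod_{Q\in E[p]\setminus\{0\}}g(Q)=p .
$$
\item Let $f\in\Kb(E)^\times$ have divisor $\sum n_R[R]$ supported on $E[p^\infty]$. Then there is a constant $C\in\Kb^\times_\Q$ such that
$$
f(P)=C\prod_R g(P-R)^{n_R}\quad\text{in }\Kb_\Q^\times
$$
for all $P\in E[p^\infty]$ outside the support of the divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from the definition and \eqref{eq: ab}. For (2), we choose $a$ so that it fixes all the points involved, and we use the norm relation
$$
\prod_{R\in E[p]}\theta_a(z+R)=\theta_a(pz).
$$
This gives the first formula. Since $\theta_a$ has order $a^2-1$ at the origin, the function $\theta_a(pz)/\theta_a(z)$ takes the value $p^{a^2-1}$ there. This gives the second formula.

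For (3), let $n$ be so large that the divisor is supported on $E[p^n]$, and take $a\equiv1\pmod{p^n}$. The functions $\prod_R\theta_a(z-R)^{n_R}$ and $f(z)^{a^2}/f(az)$ have the same divisor, so their ratio is constant. Evaluating at $P\in E[p^n]$, we see that $f(P)/\prod_Rg(P-R)^{n_R}$ does not depend on $P\in E[p^n]$. As $n$ may be taken arbitrarily large, (3) follows.
\end{proof}

\subsection{The Eisenstein distribution}

For a field $L\subset\Kb$, we denote the Kummer map by $\kappa\colon L^\times_\Q\to H^1(L,\Q_p(1))$. We put
$$
K_\infty=K(E[p^\infty]),\qquad G_\infty=\Gal(\Kb/K_\infty).
$$
The field $K_\infty$ contains the $p$-power roots of unity. Hence for $x\in(K_\infty)^\times_\Q$, the class $\kappa(x)$ is a homomorphism $G_\infty\to\Q_p(1)$, which we write as $\sigma\mapsto\kappa_\sigma(x)$. If $x\in K_\infty^\times$, its values lie in $\Z_p(1)$.

By a distribution we mean a finitely additive function on compact open sets, and by a measure we mean a bounded distribution.

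\begin{definition}
For $\sigma\in G_\infty$, the \emph{Eisenstein distribution} $\mu_\sigma$ is the $\Q_p(1)$-valued distribution on $V\setminus\{0\}$ which vanishes outside $T$ and satisfies
$$
\mu_\sigma(t+p^nT)=\kappa_\sigma(g(t_n))
$$
for all $t\in T$ and all $n$ such that $t_n\neq0$.
\end{definition}

This is well defined by Lemma \ref{lem: siegel} (2). If $V_1\cong V_2$ as Galois representations, then $E_1$ and $E_2$ have the same group $G_\infty$. We may therefore make the following definition.

\begin{definition}
An \emph{Eisenstein pair} $(\varphi,c)$ for $E_1$ and $E_2$ consists of a $G_K$-equivariant isomorphism $\varphi\colon V_1\to V_2$ and a constant $c\in\Q_p^\times$ such that $\varphi_*\mu_{1,\sigma}=c\,\mu_{2,\sigma}$ for every $\sigma\in G_\infty$.
\end{definition}

\subsection{The Eisenstein classes}

Let $k\geq1$. For each $n$, we consider the class
$$
\sum_P\cores_{K(P)/K}\bigl(\kappa(\theta_a(P))\cup P^k\bigr)\in H^1\bigl(K,(\Sym^kT)(1)/p^n\bigr).
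$$
Here $P$ runs through representatives of the Galois orbits in $E[p^n]\setminus\{0\}$, and the Kummer class is taken modulo $p^n$. By the norm relation, these classes are compatible as $n$ varies. We denote their limit by $e^k_a\in H^1(K,\Sym^kT(1))$.

\begin{definition}
For even $k\geq2$, we define the \emph{Eisenstein class} by
$$
\Eis^k(E)=(a^2-a^{-k})^{-1}e_a^k\in H^1(K,\Sym^kV(1)).
$$
\end{definition}

By \eqref{eq: ab}, this is independent of $a$. The construction is Soul\'e's twisting. For its relation to the elliptic polylogarithm, see Kings \cite{Ki}. We will only use the definition.

Let $\mu^a_\sigma$ be the distribution on $T\setminus\{0\}$ given by
\begin{equation}\label{eq: smoothing}
\mu_\sigma^a(U)=a^2\mu_\sigma(U)-\mu_\sigma(aU).
\end{equation}
Its value on $t+p^nT$ is $\kappa_\sigma(\theta_a(t_n))$, which lies in $\Z_p(1)$. Hence it extends to an even measure on $T$ of total mass zero. The restrictions to $G_\infty$ of the classes defining $e^k_a$ are Riemann sums for this measure, so that
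\begin{equation}\label{eq: moments}
e^k_a(\sigma)=\int_Tt^k\,d\mu^a_\sigma(t)\qquad(\sigma\in G_\infty).
\end{equation}

\begin{lemma}\label{lem: moments}
Let $\nu$ be a compactly supported measure on $V$. If $\int t^k\,d\nu=0$ in $\Sym^kV$ for all $k\geq k_0$, then $\nu$ vanishes on $V\setminus\{0\}$.
\end{lemma}

\begin{proof}
The hypothesis says that $\nu$ kills every homogeneous polynomial of degree at least $k_0$. Let $\ell$ be a linear form on $V$. The measure $\ell^{k_0}\nu$ kills all polynomials, so it is zero by Mahler's theorem. Hence $\nu$ vanishes on the set where $\ell\neq0$.
\end{proof}

\begin{proposition}\label{prop: classes}
Let $\varphi\colon V_1\to V_2$ be a $G_K$-equivariant isomorphism, and let $c\in\Q_p^\times$. If $(\Sym^k\varphi)(\Eis^k(E_1))=c\,\Eis^k(E_2)$ for all sufficiently large even $k$, then $(\varphi,c)$ is an Eisenstein pair.
\end{proposition}

\begin{proof}
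Fix $\sigma\in G_\infty$. The moments of odd degree of the measure $\varphi_*\mu^a_{1,\sigma}-c\,\mu^a_{2,\sigma}$ vanish because it is even. Its moments of large even degree vanish by \eqref{eq: moments}. By Lemma \ref{lem: moments}, it is zero outside the origin.

By \eqref{eq: smoothing}, the distribution $\lambda=\varphi_*\mu_{1,\sigma}-c\,\mu_{2,\sigma}$ therefore satisfies $\lambda(aU)=a^2\lambda(U)$. For every compact open set $U$ we have $a^rU=U$ for some $r\geq1$. It follows that $\lambda(U)=0$.
\end{proof}

\section{The Torelli theorem}

\subsection{Statement of the theorem}

The goal of this section is the following result.

\begin{theorem}\label{thm: pair}
Let $K$ be a $p$-discrete field, and let $(\varphi,c)$ be an Eisenstein pair for $E_1$ and $E_2$. Then $c=1$, and $\varphi$ is induced by a unique isomorphism $E_1\cong E_2$ over $K$.
\end{theorem}

We postpone the proof to \S\ref{ss: proof}, and first record two consequences. The first is immediate from Proposition \ref{prop: classes}.

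\begin{theorem}\label{thm: torelli}
Let $K$ be a $p$-discrete field, let $\varphi\colon V_1\to V_2$ be a $G_K$-equivariant isomorphism, and let $c\in\Q_p^\times$. Suppose that
\begin{equation}\label{eq: hypothesis}
(\Sym^k\varphi)(\Eis^k(E_1))=c\,\Eis^k(E_2)
\end{equation}
for all sufficiently large even $k$. Then $c=1$, and $\varphi$ is induced by a unique isomorphism $E_1\cong E_2$ over $K$.
\end{theorem}

\begin{corollary}
Given $E_1$ and $E_2$ over $K$, there is an integer $N$ such that the same conclusion holds as soon as \eqref{eq: hypothesis} is true for all even $k$ with $2\leq k\leq N$.
\end{corollary}

\begin{proof}
For each $k$, condition \eqref{eq: hypothesis} is a system of polynomial equations on the finite-dimensional space $\Hom_{G_K}(V_1,V_2)\times\Q_p$. By Hilbert's basis theorem, finitely many of these equations imply all the others.
\end{proof}

This argument gives no bound for $N$.

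The property of being an Eisenstein pair is preserved by any extension of the base field. Conversely, an isomorphism $E_1\cong E_2$ over an extension field is defined over $\Kb$. If it induces $\varphi$, then it commutes with $G_K$, since an isomorphism is determined by its effect on Tate modules. Hence we are free to enlarge $K$ in proving Theorem \ref{thm: pair}.

For the rest of this section, we therefore assume that $K$ is complete for a discrete valuation $v$, that its residue field is algebraically closed of characteristic $p$, and that our elliptic curves are semistable. The cyclotomic character of $G_K$ has infinite image, because $v$ is discrete. We extend $v$ to $\Kb$. For a finite extension $L/K$, it induces a linear form
$$
v\colon H^1(L,\Q_p(1))=\Bigl(\varprojlim_nL^\times/L^{\times p^n}\Bigr)\otimes\Q\longrightarrow\Q_p,
$$
and these forms are compatible with restriction.

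\subsection{Kummer theory in the division tower}

We first determine which Kummer classes become trivial over $K_\infty$. For a finite extension $L/K$, we let $N_L$ be the kernel of the restriction map
$$
H^1(L,\Q_p(1))\longrightarrow H^1(LK_\infty,\Q_p(1)).
$$

\begin{lemma}\label{lem: kernel}
After replacing $K$ by a finite extension, there is a class $e\in H^1(K,\Q_p(1))$ such that $N_L=\Q_pe$ for every finite extension $L/K$. If $e\neq0$, then $V$ is an extension of $\Q_p$ by $\Q_p(1)$ with class $e$, and the restriction of $e$ to $K(\mu_{p^\infty})$ is non-zero.
\end{lemma}

\begin{proof}
If $N_L=0$ for all $L$, we take $e=0$. Suppose that $N_L\neq0$. Let $\mathcal G\subset\GL(V)$ be the image of $G_L$, and let $\mathcal S$ be the kernel of the determinant on $\mathcal G$. We denote their Lie algebras by $\fg$ and $\fs$.

We have $N_L=H^1(\mathcal G,\Q_p(1))$. The abelian group $\det\mathcal G$ acts non-trivially on $\Q_p(1)$, so $H^1(\det\mathcal G,\Q_p(1))=0$. Restricting to $\mathcal S$ and differentiating, we thus embed $N_L$ in the space of linear forms $\lambda$ on $\fs$ such that
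$$
\lambda(\gamma s\gamma^{-1})=\det(\gamma)\lambda(s)\qquad(\gamma\in\mathcal G,\ s\in\fs).
$$
Such a form satisfies $\lambda([h,s])=\tr(h)\lambda(s)$ for $h\in\fg$. In particular it kills $[\fs,\fs]$. Since a non-zero $\lambda$ exists, we have $\fs\neq\mathfrak{sl}(V)$, and so $\fg$ is solvable. Hence $\fn=[\fg,\fg]$ has dimension at most one and consists of nilpotent elements.

There is an $h\in\fg$ with $\tr(h)\neq0$, so $\lambda$ is determined by its restriction to $\fn$. It follows that $\dim\fn=1$ and $\dim N_L=1$. The kernel $V^0\subset V$ of $\fn$ is a $\mathcal G$-stable line. Let $\chi_0$ and $\chi_1$ be the characters of $\mathcal G$ on $V^0$ and $V/V^0$. The group $\mathcal G$ acts on $\fn$ by $\chi_0\chi_1^{-1}$, and this must be equal to $\det=\chi_0\chi_1$. Hence $\chi_1^2=1$.

We now replace $K$ by the extension of $L$ cut out by $\chi_1$. Then $V$ is an extension of $\Q_p$ by $\Q_p(1)$. Its class $e$ is trivial over $K_\infty$. Since $\fn\neq0$, it is non-zero over every finite extension of $K(\mu_{p^\infty})$. We have shown that each of the kernels has dimension at most one, so each is spanned by $e$.
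\end{proof}

In what follows, we assume that $K$ has been enlarged as in Lemma \ref{lem: kernel}.

\begin{lemma}\label{lem: invariant}
Let $x\in(K_\infty)^\times_\Q$. If $\kappa_\sigma(x)=0$ for all $\sigma\in G_\infty$, then $x$ is fixed by $G_K$.
\end{lemma}

\begin{proof}
We may assume that $x\in L^\times$ for a finite Galois extension $L/K$ contained in $K_\infty$. Let $\tau\in\Gal(L/K)$. We have to show that $\tau x/x$ is a root of unity. The class $\kappa(x)$ lies in $N_L=\Q_pe$, so it is fixed by $\tau$. Thus $\kappa(\tau x/x)=0$ in $H^1(L,\Q_p(1))$.

The element $\tau x/x$ is a unit. Since $\Gal(L/K)$ acts trivially on the residue field, the residue class of $\tau x/x$ is multiplicative in $\tau$, and hence has finite order. So some power $y$ of $\tau x/x$ is a principal unit.

The principal units form a direct factor of $L^\times$, and no principal unit other than $1$ is a $p^n$-th power for all $n$. Hence they embed in $\varprojlim L^\times/L^{\times p^n}$. As $\kappa(y)=0$, we conclude that $y$ has finite order.
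\end{proof}

To make use of this lemma, we need many torsion points which are conjugate to a fixed translate of themselves.

\begin{lemma}\label{lem: moves}
Let $U\subset T\setminus\{0\}$ be a non-empty open set. There are a coset $t+p^rT\subset U$ and a point $R\in E[p]\setminus\{0\}$ with the following property. For all sufficiently large $n$, every point $P$ of
$$
S_n=t_n+E[p^{n-r}]
$$
is conjugate to $P+R$ under $G_K$.
\end{lemma}

\begin{proof}
The image of $G_K$ in $\GL(T)$ is infinite. Hence some $\tau\in G_K$ acts on $T$ as $\exp(A)$ with $0\neq A\in p^2\End(T)$. Choose $t\in U$ with $At\neq0$, and write $At=p^bs$ with $s\in T\setminus pT$. Choose $r>b$ such that $t+p^rT\subset U$. For $t'\in t+p^rT$ and $j>b$, we have
$$
\tau^{p^j}t'\equiv t'+p^jAt'\equiv t'+p^{j+b}s\pmod{p^{j+b+1}T}.
$$
For $n=j+b+1$, this says that $\tau^{p^j}t'_n=t'_n+s_1$. The points $t'_n$ are exactly the points of $S_n$, so we may take $R=s_1$.
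\end{proof}

For $R\in E[p]\setminus\{0\}$, we let $f_R\in\Kb(E)^\times$ be a function with divisor $p[-R]-p[0]$. By Lemma \ref{lem: siegel} (3), we may scale it so that
\begin{equation}\label{eq: fR}
f_R(P)=\bigl(g(P+R)/g(P)\bigr)^p\quad\text{in }\Kb^\times_\Q
\end{equation}
for all $P\in E[p^\infty]$ other than $0$ and $-R$.

\subsection{The support of the Eisenstein distribution}

We will use the Manin--Mumford theorem in the following form, due to Hindry \cite{Hi} (see also \cite{Mc}). Consider a semi-abelian variety over an algebraically closed field of characteristic zero, and an irreducible closed subvariety in which the torsion points are Zariski dense. Then this subvariety is a translate of a connected algebraic subgroup.

\begin{lemma}\label{lem: MM}
Let $A$ be an abelian variety over $\Kb$, and let $F$ be a rational function on $A$. Let $S$ be a set of torsion points at which $F$ is regular and takes roots of unity as values. Then every irreducible component of the Zariski closure of $S$ is a translate of an abelian subvariety, and $F$ is constant on it.
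\end{lemma}

\begin{proof}
Let $Z$ be such a component, and let $Z'\subset A\times\Gm$ be the closure of the graph of $F|_Z$. Since $S\cap Z$ is dense in $Z$, the torsion points are dense in $Z'$. Hence $Z'$ is a translate of a connected subgroup $H$. The projection $Z'\to Z$ is birational, so $H$ does not contain $\Gm$. Therefore $H$ is an abelian variety, and its projection to $\Gm$ is trivial. This proves both assertions.
\end{proof}

\begin{proposition}\label{prop: support}
For every non-empty open set $U\subset T\setminus\{0\}$, there is a $\sigma\in G_\infty$ such that the restriction of $\mu_\sigma$ to $U$ is non-zero.
\end{proposition}

\begin{proof}
Suppose that this is false, and take $R$ and $S_n$ as in Lemma \ref{lem: moves}. For large $n$ and $P\in S_n$, we have $\kappa_\sigma(g(P))=0$ for all $\sigma\in G_\infty$.By Lemma \ref{lem: invariant}, the value $g(P)$ is fixed by $G_K$, so that $g(P+R)=g(P)$. By \eqref{eq: fR}, the value $f_R(P)$ is a root of unity. This holds for infinitely many $P$. Lemma \ref{lem: MM} then shows that $f_R$ is constant, which is absurd.
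\end{proof}

Proposition \ref{prop: support} for an extension of the base field implies it for the base field. Hence it is true over every $p$-discrete field.

\subsection{Proof of the theorem}\label{ss: proof}

Let $(\varphi,c)$ be an Eisenstein pair. By Proposition \ref{prop: support}, neither of the open sets $\varphi(T_1)\setminus T_2$ and $T_2\setminus\varphi(T_1)$ can be non-empty. Thus $\varphi(T_1)=T_2$. We denote again by $\varphi$ the induced isomorphism $E_1[p^\infty]\to E_2[p^\infty]$. The hypothesis now reads
\begin{equation}\label{eq: values}
\kappa_\sigma(g_1(P))=c\,\kappa_\sigma(g_2(\varphi P))\qquad(\sigma\in G_\infty,\ 0\neq P\in E_1[p^\infty]).
\end{equation}
Since $c$ is a priori only a $p$-adic number, this is not yet an algebraic relation.

\begin{lemma}\label{lem: c}
We have $c=1$.
\end{lemma}

\begin{proof}
We sum \eqref{eq: values} over the points of order $p$. By Lemma \ref{lem: siegel} (2), we obtain $(1-c)\kappa(p)\in\Q_pe$. If $v(e)=0$, this gives $(1-c)v(p)=0$, and we are done.

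Suppose that $v(e)\neq0$. An extension of $\Q_p$ by $\Q_p(1)$ whose class has non-zero valuation is not crystalline. Hence neither curve has good reduction, and $E_i=\Gm/q_i^{\Z}$ is a Tate curve for $i=1,2$. The only $G_K$-stable line in $V_i$ is the one coming from $\mu_{p^\infty}$. So $\varphi$ maps $\mu_{p^\infty}\subset E_1[p^\infty]$ onto $\mu_{p^\infty}\subset E_2[p^\infty]$.

On the Tate curve with parameter $q$, we have
$$
\theta_a(w)=q^{(a^2-1)/12}(-w)^{(a-a^2)/2}\,\gamma(w)^{a^2}/\gamma(w^a),
$$
where $\gamma(w)=\prod_{j\geq0}(1-q^jw)\prod_{j\geq1}(1-q^jw^{-1})$ (\cite{Ka} Proposition 1.3). For a root of unity $\zeta$ of order $p^n>1$, this gives
\begin{equation}\label{eq: tate}
v(\theta_a(\zeta))=(a^2-1)\Bigl(\frac{v(q)}{12}+\frac{v(p)}{p^{n-1}(p-1)}\Bigr).
\end{equation}

Choose such a root of unity $\zeta_n\in E_1[p^\infty]$ for each $n\geq1$. By \eqref{eq: values}, Lemma \ref{lem: siegel} (1) and Lemma \ref{lem: kernel}, there are numbers $b_n\in\Q_p$ such that
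\begin{equation}\label{eq: bn}
\kappa(\theta_{1,a}(\zeta_n))-c\,\kappa(\theta_{2,a}(\varphi\zeta_n))=b_ne\quad\text{in }H^1(K(\mu_{p^n}),\Q_p(1)).
\end{equation}
We restrict this equality to $K(\mu_{p^\infty})$. The left hand side becomes a homomorphism with values in $\Z_p(1)+c\,\Z_p(1)$, and $e$ becomes a non-zero homomorphism. Hence the sequence $(b_n)$ is bounded in $\Q_p$.

We now apply $v$ to \eqref{eq: bn} and use \eqref{eq: tate}. We find that $(1-c)p^{-n}$ is bounded in $\Q_p$ as $n\to\infty$. Therefore $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: pair}]
By \eqref{eq: values}, Lemma \ref{lem: c} and Lemma \ref{lem: invariant}, the quotient $g_1(P)/g_2(\varphi P)$ is fixed by $G_K$. Since $\varphi$ is equivariant, this quotient depends only on the Galois orbit of $P$.

We apply Lemma \ref{lem: moves} to $T_1\setminus\{0\}$, and consider the non-constant function
$$
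F(x,y)=f_R(x)/f_{\varphi R}(y)
$$
on $E_1\times E_2$. By \eqref{eq: fR}, the value $F(P,\varphi P)$ is a root of unity for all large $n$ and all $P\in S_n$. Let $M$ be the number of irreducible components of the Zariski closure of these points $(P,\varphi P)$. By Lemma \ref{lem: MM}, each component has dimension at most one.

The set $S_n$ has $p^{2(n-r)}$ elements. Hence there is a component $Z$ which, for infinitely many $n$, contains at least $p^{2(n-r)}/M$ of the points $(P,\varphi P)$ with $P\in S_n$. It is a translate of an elliptic curve $B\subset E_1\times E_2$. Consider the homomorphism
$$
\psi\colon E_1[p^\infty]\longrightarrow(E_1\times E_2)/B,\qquad P\longmapsto(P,\varphi P).
$$
For infinitely many $n$, its restriction to $E_1[p^n]$ has a fibre with at least $p^{2(n-r)}/M$ elements, so that $\psi(E_1[p^n])$ has order at most $Mp^{2r}$. Thus the image of $\psi$ is finite. It is also divisible, so $\psi=0$.

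It follows that $B$ contains the graph of $\varphi$, and that $Z=B$. In particular, both projections $\mathrm{pr}_i\colon B\to E_i$ are isogenies. By Lemma \ref{lem: MM}, the function $F$ is constant on $B$. Hence $\mathrm{pr}_1^*f_R$ and $\mathrm{pr}_2^*f_{\varphi R}$ have the same poles, which means that $\ker\mathrm{pr}_1=\ker\mathrm{pr}_2$. These two kernels have trivial intersection, so both are trivial. Therefore $B$ is the graph of an isomorphism $E_1\cong E_2$ which induces $\varphi$.
\end{proof}

\section{The fundamental group of a once-punctured elliptic curve}

In this section, we show that the Eisenstein distribution can be read off from the centre-by-metabelian quotient of the fundamental group. In \S\ref{ss: pi1} and \S\ref{ss: lie}, the field $K$ is again any field of characteristic zero. All commutator subgroups and ideals are understood to be closed, and all maps to be continuous.

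\subsection{The Eisenstein distribution and the fundamental group}\label{ss: pi1}

Let $X=E\setminus\{0\}$. Let $\mathcal F$ be the maximal pro-$p$ extension of $\Kb(X)$ which is unramified over $X$, and put
$$
\Pi=\Gal(\mathcal F/\Kb(X)),\qquad\pi=\Gal(\mathcal F/K(X)).
$$
We regard $X_n=E\setminus E[p^n]$ as a covering of $X$ through $[p^n]$, and we embed the tower of fields $\Kb(X_n)$ in $\mathcal F$. We identify $\Pi/\Pi'$ with $T$ in such a way that an element $\gamma$ with image $t$ acts on functions on $X_n$ by
$$
(\gamma^{-1}f)(P)=f(P+t_n).
$$

We fix a place of $\mathcal F$ which lies above the origin of every $X_n$. Let $D\subset\pi$ be its decomposition group, and let $I=D\cap\Pi=\Z_p(1)$ be its inertia group. The map $D\to G_K$ is surjective.

The group $\Pi$ is a free pro-$p$ group on two generators $x$, $y$, which may be chosen so that $[x,y]=xyx^{-1}y^{-1}$ generates $I$. Under conjugation, $\Pi'/\Pi''$ is a free $\Z_p[[T]]$-module with basis $[x,y]$ (see \cite{Ih}). We may therefore regard its elements as measures on $T$ with values in $I=\Z_p(1)$.

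\begin{lemma}\label{lem: inner}
An automorphism of $\Pi/\Pi''$ which is trivial on $T$ and fixes $[x,y]$ is the conjugation by a unique element of $\Pi'/\Pi''$.
\end{lemma}

\begin{proof}
Such an automorphism is $\Z_p[[T]]$-linear on $\Pi'/\Pi''$, and hence is the identity there. So it has the form $\gamma\mapsto b(\gamma)\gamma$ for a cocycle $b\colon T\to\Pi'/\Pi''$. We have $(y-1)b(x)=(x-1)b(y)$, and $\Z_p[[T]]$ is the ring of power series in $x-1$ and $y-1$. Hence $b(\gamma)=(1-\gamma)m$ for a unique $m\in\Pi'/\Pi''$, and the automorphism is the conjugation by $m$.
\end{proof}

Let $\delta\in D$ be an element whose image $\sigma\in G_K$ lies in $G_\infty$. The conjugation by $\delta$ is trivial on $T$ and on $I$. We denote by $m_\delta\in\Pi'/\Pi''$ the measure given by Lemma \ref{lem: inner}. The next proposition is a form of Nakamura's formula \cite{Na2}.

\begin{proposition}\label{prop: nakamura}
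The restriction of $m_\delta$ to $T\setminus\{0\}$ is $\mu_\sigma$.
\end{proposition}

\begin{proof}
Fix $n\geq1$. For $P\in E[p^n]$, we write $m_n(P)$ for the mass of the set $\{t\mid t_n=P\}$ with respect to $m_\delta$. Let $f\in K_\infty(X_n)^\times$ have divisor $\sum n_R[R]$ supported on $E[p^n]$. The action on the $p$-power roots of $f$ defines a homomorphism
$$
\kappa_f\colon\Gal(\mathcal F/K_\infty(X_n))\longrightarrow\Z_p(1).
$$
Its source contains $\Pi'$, so it kills $\Pi''$. The source also contains $\delta$, because $E[p^n]$ acts freely on the points above the origin.

For $Q\in E[p^n]$ we put $f^Q(P)=f(P+Q)$. If $\gamma\in\Pi$ has image $Q$ in $E[p^n]$, then $\kappa_f(\gamma\eta\gamma^{-1})=\kappa_{f^Q}(\eta)$ for all $\eta$. On $I$, the map $\kappa_f$ is the multiplication by $\ord_0(f)$. These two facts give
$$
\kappa_{f^Q}(m_\delta)=\sum_Pm_n(P)\ord_{P+Q}(f)=\sum_Rn_R\,m_n(R-Q).
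$$
If $Q$ is not in the support of the divisor, then $f^Q$ is a unit at the origin, and so $\kappa_{f^Q}(\delta)=\kappa_\sigma(f(Q))$.

The element $m_\delta^{-1}\delta$ of $\pi/\Pi''$ commutes with $\Pi/\Pi''$. Hence $\kappa_{f^Q}(m_\delta^{-1}\delta)$ does not depend on $Q$. For $P\neq0$, put
$$
h_n(P)=m_n(P)-\kappa_\sigma(g(P)).
$$
Using Lemma \ref{lem: siegel} (1) and (3), we conclude that $\sum_Rn_Rh_n(R-Q)$ takes the same value at all points $Q$ outside the support.

We apply this to the principal divisor $p^n[R]-p^n[0]$. We find that the difference $\beta(R)=h_n(P+R)-h_n(P)$ is independent of $P\neq0,-R$. Since $E[p^n]$ has at least four elements, $\beta$ is additive. As $\Q_p(1)$ is torsion-free, we get $\beta=0$. Thus $h_n$ is a constant.

The additivity of $m_\delta$ and $\mu_\sigma$ gives $h_n=p^2h_{n+1}$. On the other hand, evaluating at a fixed point of order $p$ shows that the sequence $(h_n)$ is bounded. Hence $h_n=0$ for every $n$.
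\end{proof}

The element $m_\delta$ depends on the lift $\delta$, and the outer action of $\sigma$ on $\Pi/\Pi''$ is trivial. In order to recover $\mu_\sigma$ from the outer action, we must therefore go one step further.

\subsection{The centre-by-metabelian Lie algebra}\label{ss: lie}

The Lie algebra $\fp$ of the $\Q_p$-unipotent completion of $\Pi$ is a completed free Lie algebra on two generators, and $\fp/\fp'=V$. Put $z=\log[x,y]$. By correcting $\log x$ and $\log y$ degree by degree, we find free generators $\mathsf x$, $\mathsf y$ of $\fp$ such that $[\mathsf x,\mathsf y]=z$. We use the same letters for their images in $V$. Let
$$
\mathcal R=\prod_{k\geq0}\Sym^kV=\Q_p[[\mathsf x,\mathsf y]].
$$
We view elements of $\mathcal R$ as formal functions $f(\xi)$ of $\xi\in V^\vee$, and we write $f^-(\xi)=f(-\xi)$. We equip $\mathcal R$ with the Poisson bracket such that $\{\mathsf x,\mathsf y\}=1$.

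Under the adjoint action, $\fp'/\fp''$ is a free $\mathcal R$-module with basis $z$. The image of $m_\delta$ in this module is $M_\delta z$, where
\begin{equation}\label{eq: M}
M_\delta=\int_T\exp(t)\,dm_\delta(t)=\sum_{k\geq0}\frac1{k!}\int_Tt^k\,dm_\delta(t).
\end{equation}
Here we have trivialized $\Z_p(1)$ by the generator $[x,y]$. We put
$$
\fm=\fp/\fp'',\qquad\fq=\fp/[\fp,\fp''],\qquad\fz=\fp''/[\fp,\fp''].
$$
Then $\fq$ is a central extension of $\fm$ by $\fz$, and the centre of $\fm$ is zero.

An automorphism of $\fq$ which is trivial on $\fm$ has the form $1+d$ with $d\in\Hom(V,\fz)$. If it is inner, then it is defined by an element of $\fz$, and so $d=0$. Every $\sigma\in G_\infty$ acts on $\fm$ by an inner automorphism. This justifies the following definition.

\begin{definition}
For $\sigma\in G_\infty$, we let $d_\sigma\in\Hom(V,\fz)$ be the unique element such that $1+d_\sigma$ represents the outer action of $\sigma$ on $\fq$.
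\end{definition}

By the theorem of Shirshov and Witt, $\fp'$ is again a completed free Lie algebra. Hence $\fp''/[\fp',\fp'']$ is the completed exterior square of $\mathcal Rz$. We may thus define a map $\Psi$ from this space to the formal functions of two variables $\xi,\xi'\in V^\vee$ by
$$
\Psi([fz,hz])=f(\xi)h(\xi')-f(\xi')h(\xi).
$$
Under $\Psi$, the adjoint action of $t\in V$ becomes the multiplication by $t(\xi+\xi')$. Setting $\xi'=-\xi$, we therefore obtain a map
\begin{equation}\label{eq: rho}
\rho\colon\fz\longrightarrow\mathcal R,\qquad\rho([fz,hz])=fh^--f^-h .
\end{equation}

\begin{proposition}\label{prop: poisson}
Let $\delta\in D$ have image $\sigma\in G_\infty$. Then $\rho(d_\sigma(t))=\{t,M_\delta\}$ for all $t\in V$.
\end{proposition}

\begin{proof}
Write $M=M_\delta$, and lift $Mz$ to $W\in\fp'$. Let $A$ be the automorphism of $\fp$ induced by the conjugation by $\delta$. Then $A(z)=z$, and $B=\exp(-\ad W)\circ A$ is trivial on $\fm$. We may write $B(\mathsf x)=\mathsf x+r$ and $B(\mathsf y)=\mathsf y+s$, where $r,s\in\fp''$ lift $d_\sigma(\mathsf x)$ and $d_\sigma(\mathsf y)$.

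Computing $B(z)=[B(\mathsf x),B(\mathsf y)]$ modulo $[\fp',\fp'']$, we obtain
$$
[\mathsf x,s]-[\mathsf y,r]\equiv-[W,z].
$$
We apply $\Psi$ and put $\xi'=-\xi+\eta$. This gives
$$
\mathsf x(\eta)\Psi(s)-\mathsf y(\eta)\Psi(r)=M(-\xi+\eta)-M(\xi).
$$
Setting $\eta=0$ shows that $M^-=M$, so the right hand side is $M(\xi-\eta)-M(\xi)$. Comparing the terms of degree one in $\eta$, we find that $\rho(r)=\partial M/\partial\mathsf y$ and $\rho(s)=-\partial M/\partial\mathsf x$. This is the assertion.
\end{proof}

\subsection{The Grothendieck conjecture}

We now assume that $K$ is $p$-discrete. An \emph{outer isomorphism} is an isomorphism taken modulo inner automorphisms.

\begin{theorem}\label{thm: GC}
Let $\fl$ stand for $\fq$, for $\fp/\fp^{(m)}$ with $m\geq3$, or for $\fp$.
\begin{enumerate}
\item For every $G_K$-equivariant outer isomorphism $\fl_1\to\fl_2$, the induced map $V_1\to V_2$ comes from a unique isomorphism $X_1\cong X_2$ over $K$.
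\item Suppose that $E_1(L)[p^\infty]$ is finite for every finite extension $L/K$. Then the $K$-isomorphisms $X_1\to X_2$ correspond bijectively to the $G_K$-equivariant outer isomorphisms $\fl_1\to\fl_2$.
\end{enumerate}
\end{theorem}

The hypothesis of (2) holds over finite extensions of $\Q_p$. It then holds over all sub-$p$-adic fields, since specialization is injective on torsion points in characteristic zero.

We do not assume in the theorem that the isomorphism respects the inertia groups. The following lemma makes up for this.

\begin{lemma}\label{lem: HT}
For $k\geq0$ and $j\geq1$, the representation $\Sym^kV(j)$ has no non-zero $G_K$-invariants. There is a line $\ell\subset V$ such that $(\Sym^kV)^{G_K}\subset\Sym^k\ell$ for all $k\geq1$. If $E(L)[p^\infty]$ is finite for every finite extension $L/K$, then $(\Sym^kV)^{G_K}=0$ for all $k\geq1$.
\end{lemma}

\begin{proof}
For the first two assertions, we may enlarge $K$ as in \S2. Let $C$ be the completion of $\Kb$. By Tate's theorems \cite{Ta}, we have $H^0(K,C(i))=H^1(K,C(i))=0$ for $i\neq0$, and $V\otimes C\cong C\oplus C(1)$. For a Tate curve, this decomposition follows from the vanishing of $H^1(K,C(1))$. The first assertion is now clear.

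It also follows that any invariant $F\in\Sym^kV$ is a multiple of $e_0^k$, where $e_0$ spans the summand $C$. Suppose that $F\neq0$. Then $F$ is a binary form over $\Q_p$ with only one root, so the line $Ce_0$ is defined over $\Q_p$. We take this line for $\ell$. If there are no non-zero invariants, any line will do.

Finally, if there is a non-zero invariant over the original field $K$, then $G_K$ acts on $\ell$ through a character of finite order. In that case $E(L)[p^\infty]$ is infinite for some finite extension $L/K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: GC}]
We first prove (1). Since $\fq$ is a characteristic quotient of $\fl$, we may assume that we are given an isomorphism $\alpha\colon\fq_1\to\fq_2$ which is equivariant up to inner automorphisms. It induces an equivariant isomorphism $\varphi\colon V_1\to V_2$, which we extend to a map $\mathcal R_1\to\mathcal R_2$. There is a unit $u\in\mathcal R_2^\times$ such that
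$$
\alpha(fz_1)=\varphi(f)\,u\,z_2\quad\text{in }\fp_2'/\fp_2''
$$
for all $f\in\mathcal R_1$. Let $u_0$ be the constant term of $u$. By \eqref{eq: rho} and the normalization of the Poisson bracket, we have
\begin{equation}\label{eq: transport}
\rho_2\circ\alpha=uu^-\cdot(\varphi\circ\rho_1),\qquad\{\varphi f,\varphi h\}=u_0\,\varphi\{f,h\}.
\end{equation}

Let $\sigma\in G_\infty$. We choose lifts of $\sigma$ to $D_1$ and $D_2$, and we denote the corresponding measures by $m_1$, $m_2$ and the series \eqref{eq: M} by $M_1$, $M_2$. The uniqueness of $d_\sigma$ gives $d_{2,\sigma}\circ\varphi=\alpha\circ d_{1,\sigma}$. Put $w=uu^-/u_0$. By Proposition \ref{prop: poisson} and \eqref{eq: transport}, we have $\{t,M_2\}=w\{t,\varphi M_1\}$ for all $t\in V_2$. In terms of differentials of power series, this says that
\begin{equation}\label{eq: dM}
\mathrm d(\varphi M_1)=w^{-1}\,\mathrm dM_2 .
\end{equation}

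We claim that $w$ is constant. A lift to $D_i$ of an element $\tau\in G_K$ multiplies $z_i$ by the cyclotomic character of $\tau$. An inner automorphism acts on $\fp_2'/\fp_2''$ as the multiplication by $\exp(t)$ for some $t\in V_2$. Hence the equivariance of $\alpha$ shows that $u/\tau(u)\in\exp(V_2)$.

It follows that the homogeneous components of $\log(u/u_0)$ of degree at least two are $G_K$-invariant. The component of degree one cancels in $uu^-$. By Lemma \ref{lem: HT}, there is therefore a basis $s$, $s'$ of $V_2$ such that $w\in\Q_p[[s]]$.

Taking the exterior derivative of \eqref{eq: dM}, we obtain $\mathrm dw\wedge\mathrm dM_2=0$. Suppose that $w$ is not constant. Then $\partial M_2/\partial s'=0$, so the moment of degree $k$ of $m_2$ is a multiple of $s^k$ for every $k$. Let $\lambda$ be a non-zero linear form on $V_2$ with $\lambda(s)=0$. The measure $\lambda m_2$ kills all polynomials, so $m_2$ vanishes outside the line $\Q_ps$. This holds for every $\sigma\in G_\infty$, which contradicts Propositions \ref{prop: nakamura} and \ref{prop: support}. The claim follows.

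We now have $w=u_0$, and \eqref{eq: dM} shows that $M_2-u_0\,\varphi M_1$ is a constant. By Lemma \ref{lem: moments}, we have $m_2=u_0\,\varphi_*m_1$ outside the origin. The number $u_0$ and the two trivializations of $\Z_p(1)$ do not depend on $\sigma$. Hence Proposition \ref{prop: nakamura} shows that $(\varphi,c)$ is an Eisenstein pair for some $c\in\Q_p^\times$. The isomorphisms $X_1\to X_2$ are exactly the restrictions of the isomorphisms of elliptic curves $E_1\to E_2$. Thus (1) follows from Theorem \ref{thm: pair}.

We next prove (2). By (1), it is enough to show that an equivariant outer automorphism of $\fl=\fl_1$ which is trivial on $V$ is trivial. For $n\geq1$, let $\mathcal U_n$ be the group of outer classes of automorphisms which are trivial modulo the $(n+1)$-st term of the lower central series. The inner automorphisms form a closed subgroup of the pro-unipotent group of automorphisms which are trivial on $V$. Hence $\bigcap_n\mathcal U_n=1$.

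As a representation of $\GL(V)$, the group $\mathcal U_n/\mathcal U_{n+1}$ is a quotient of $\Hom(V,\mathrm{gr}^{n+1}\fp)$. Since $\mathrm{gr}^{n+1}\fp$ is a quotient of $V^{\otimes(n-1)}\otimes\det V$, it is a quotient of $V^{\otimes n}$. As a representation of $G_K$, it is thus a direct sum of terms $\Sym^kV(j)$ with $k,j\geq0$ and $k+2j=n$. By Lemma \ref{lem: HT}, it has no non-zero invariants. So an element of $\mathcal U_1$ which commutes with $G_K$ lies in every $\mathcal U_n$, and is trivial.
\end{proof}

\begin{corollary}\label{cor: groups}
Let $K$ be a $p$-discrete field. Let $N$ stand for $[\Pi,\Pi'']$, or for the $m$-th derived subgroup of $\Pi$ with $m\geq3$. Then $X_1\cong X_2$ over $K$ if and only if $\pi_1/N_1\cong\pi_2/N_2$ as profinite groups over $G_K$.
\end{corollary}

\begin{proof}
An isomorphism over $G_K$ restricts to an equivariant outer isomorphism $\Pi_1/N_1\to\Pi_2/N_2$. We pass to the Lie algebras of the unipotent completions and apply Theorem \ref{thm: GC} (1). The converse is clear.
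\end{proof}

\appendix

\section{The metabelian quotient}

Chen and Deligne \cite{CD} showed that the outer Galois action on the metabelian fundamental group of a once-punctured elliptic curve is determined by the action on the Tate module. We recall the argument in the pro-$p$ case, because it shows that the bound $m\geq3$ in Corollary \ref{cor: groups} is sharp.

\begin{proposition}
Let $K$ be a field of characteristic zero. Every $G_K$-equivariant isomorphism $\varphi\colon T_1\to T_2$ is induced by an isomorphism $\pi_1/\Pi_1''\to\pi_2/\Pi_2''$ over $G_K$.
\end{proposition}

\begin{proof}
We write $\Pi'/\Pi''$ additively and put $z=[x,y]$. By freeness, $\varphi$ lifts to an isomorphism $\alpha\colon\Pi_1/\Pi_1''\to\Pi_2/\Pi_2''$. We have $\alpha(z_1)=uz_2$ for a unit $u\in\Z_p[[T_2]]^\times$.

For $r,s\in\Z_p[[T]]$, consider the automorphism of $\Pi/\Pi''$ given by $x\mapsto(rz)x$ and $y\mapsto(sz)y$. It is trivial on $T$, and it multiplies $z$ by
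$$
1+(1-y)r+(x-1)s.
$$
Every unit with augmentation $1$ has this form. We may therefore choose $\alpha$ so that $u\in\Z_p^\times$, that is, so that $\alpha(I_1)=I_2$.

The constant $u$ is then determined by $\varphi$. By Lemma \ref{lem: inner}, a lift with $\alpha(I_1)=I_2$ is unique up to an inner automorphism. Since $D_i$ normalizes $I_i$, this uniqueness shows that $\alpha$ commutes with the outer actions of $G_K$. Finally, $\Pi/\Pi''$ has trivial centre, so the extension $\pi/\Pi''$ of $G_K$ is determined by the outer action.
\end{proof}

For example, suppose that $E_1$ and $E_2$ have different $j$-invariants and are related by an isogeny over $K$ of prime degree $l\neq p$. Over a $p$-adic field, one may take the Tate curves with parameters $q$ and $q^l$. Then $\pi_1/\Pi_1''$ and $\pi_2/\Pi_2''$ are isomorphic over $G_K$, although $X_1$ and $X_2$ are not isomorphic even over $\Kb$.

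\end{document}
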